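# The phase diagram for local times and level sets of Weierstrass functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b\ge2$ be an integer and $0<\lambda<1$. We prove that $\sum\lambda^n\cos(2\pi b^nx)$ has a local time if and only if $\lambda b\ne1$. This answers a question of Geman and Horowitz for all these functions and proves a conjecture of Leclerc, Sabri and Sahlsten. If $\lambda b=1$, almost every level set is finite. If $\lambda b>1$, almost every nonempty level set has Hausdorff dimension $1+\log_b\lambda$. The results for $\lambda b\ge1$ extend to analytic generators, to Takagi functions, and to all Lipschitz perturbations.

## 1. Introduction

The *occupation measure* of a continuous $F:[0,1]\to\mathbb R$ is $\mu_F(E)=|F^{-1}(E)|$, where $|\cdot|$ is Lebesgue measure. If $\mu_F$ is absolutely continuous, its density is the *local time* of $F$. We study
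$$W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx),\qquad \alpha=-\log_b\lambda,$$
where $\phi$ is continuous and $1$-periodic, $b\ge2$ is an integer, and $0<\lambda<1$. The classical case is $\phi(x)=\cos2\pi x$.

In 1980 Geman and Horowitz [GH] asked which explicit Fourier series, such as Weierstrass's, have a local time. Leclerc, Sabri and Sahlsten [LSS, §1.6(e)] conjectured, in spectral language, that in the classical case $\mu_W$ is absolutely continuous for $\lambda b\neq1$ and singular continuous for $\lambda b=1$.

### Previous results

* **$\lambda b<1$.** In the classical case $W$ is $C^1$ and $W'$ is a nonzero lacunary series. Hence $W'\ne0$ almost everywhere and $\mu_W$ is absolutely continuous; see [LSS, §1.5].

* **$\lambda b=1$.** Buczolich proved singularity and finiteness of almost every level set for the Takagi function [B1] and for $cx+\sum2^{-n}\sin(2\pi2^nx)$ [B2]. Allaart proved finiteness for signed Takagi functions [A1], and both properties for the van der Waerden functions [A2]. Earlier work includes [AP] and [AHP]. The latter gives singularity for $\sum a_nb^{-n}\cos(2\pi b^nx)$ when $a_n\to0$ and $\sum a_n^2=\infty$. The classical cosine case is listed as open in [LSS].

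* **$\lambda b>1$.** For nonconstant analytic $\phi$, a local time exists, and is even $C^k$, when $b$ is sufficiently large in terms of $\lambda,\phi,k$ [LSS, Corollary 1.3]. For $b=2$ and $\phi=\operatorname{dist}(\cdot,\mathbb Z)$, it exists when $\lambda=2^{-1/m}$, $m\ge7$ [IMP]. It also exists for randomized series [Ro] and for prevalent $\phi$ [BKM]. For prevalent $\phi$, [BKM] shows that the level sets have dimension $1-\alpha$ for a set of levels of positive measure.

### New results

**Theorem 1.** *Let $1/b\le\lambda<1$. Assume one of the following:*

* *$\phi$ is real analytic and $W$ is not Lipschitz;*
* *$b=2$ and $\phi=\operatorname{dist}(\cdot,\mathbb Z)$.*

*Let $g:[0,1]\to\mathbb R$ be any Lipschitz function, and put $F=W+g$.*

*(a) If $\lambda b=1$, then $\mu_F$ is singular and has no atoms, and $F^{-1}(y)$ is finite for Lebesgue-almost every $y$.*

*(b) If $\lambda b>1$, then $\mu_F$ has a density in $L^q$ for some $q>1$ independent of $g$. For Lebesgue-almost every $y\in F([0,1])$, the density is positive at $y$ and*
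$$\dim_HF^{-1}(y)=\dim_BF^{-1}(y)=1-\alpha .$$

Taking $g$ linear describes the slices of the graph in every nonvertical direction.

The classical function is not Lipschitz when $\lambda b\ge1$, by Parseval's identity. Together with the known case $\lambda b<1$, Theorem 1 therefore proves the conjecture.

**Corollary 2.** *The function $\sum\lambda^n\cos(2\pi b^nx)$ has a local time if and only if $\lambda b\ne1$. The operator*
$$(Hu)(k)=\sum_{n\ge0}\lambda^n\big(u(k+b^n)+u(k-b^n)\big)$$
*on $\ell^2(\mathbb Z)$ has purely absolutely continuous spectrum if $\lambda b\ne1$, and purely singular continuous spectrum if $\lambda b=1$.*

The second statement follows because $H$ is unitarily equivalent to multiplication by $2W$ on $L^2[0,1]$.

Part (a) comes from a theorem that needs no self-similarity. A *cell of level $n$* is an interval $[jb^{-n},(j+1)b^{-n}]\subset[0,1]$ with $j$ an integer. For a cell $I$, let $f_I$ be the affine function that agrees with $f$ at the endpoints of $I$, and put
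$$\operatorname{dev}(f,I)=|I|^{-1}\max_I|f-f_I| .$$

**Theorem 3.** *Let $f$ be continuous, and suppose that $0<c\le\operatorname{dev}(f,I)\le A$ for all sufficiently short cells $I$. Then the conclusions of Theorem 1(a) hold for $F=f+g$, for every Lipschitz $g$.*

*The hypothesis holds, with dyadic cells, for:*

*(i) $\sum_{n\ge0}\Lambda^{-n}\cos(2\pi\Lambda^nx+\vartheta_n)$, for every real $\Lambda>1$ and arbitrary phases $\vartheta_n$;*

*(ii) $\sum_{n\ge0}2^{-n}\varepsilon_n(x)\operatorname{dist}(2^nx,\mathbb Z)$, where $\varepsilon_n=\pm1$ is constant inside each dyadic cell of level $n$.*

We do not treat noninteger $b$ when $\lambda b>1$, and we do not recover the smoothness obtained in [LSS] for large $b$.

### Method and credit

The starting point is Allaart's proof [A1] that almost every level set of the Takagi function is finite, which builds on [B1]. He cuts the graph into small copies of itself, called humps, and shows that what remains after deleting them is piecewise monotone. He then applies the Borel–Cantelli lemma to the projections of the humps onto the vertical axis.

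His count of these projections uses an exact symmetry that places many humps at the same height. In Section 2 we keep his scheme and replace the symmetry by the divergence of the harmonic series.

When $\lambda b>1$, every cell carries a rescaled copy of the graph, up to a Lipschitz term. We again study the projections of the copies. This time a large sieve inequality shows that their fine oscillations cancel (Sections 3–5).

That part uses Ledrappier's slope measures [Le], and theorems of Shen and Ren about them. Other ideas in it have the following precedents.

* Scale invariance of the $L^1$ norms of Littlewood–Paley pieces is used for projection problems in [ARW, JS].
* Resampling the distant past, and the threshold $\beta>\alpha$ below, occur in Liu's work on graph dimension [Li]. The threshold corresponds to Falconer's bound on exceptional projections [F].
* Lemma 8 adapts an argument from [SS].

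## 2. The critical case

By cutting $[0,1]$ into short cells and rescaling, we may assume that the bounds on $\operatorname{dev}$ hold for all cells. A cell $Q\subset I$ has *depth* $d$ in $I$ if $|Q|=b^{-d}|I|$. Cells of depth one are *children*.

Let $s(I)$ be the slope of $f_I$, and put $K=2bA$. The upper bound on $\operatorname{dev}$ gives
$$|s(I')-s(I)|\le K\ \text{ for each child }I',\qquad |f(I)|\le(|s(I)|+2A)|I|. \tag{1}$$
Call a cell $H$ a *hump* if $|s(H)|\le K+1$. With $C_0=2K+1$, it follows from (1) that
$$|f(Q)|\le C_0(d+1)|Q|\quad\text{if $Q$ has depth $d$ in a hump.} \tag{2}$$
Let $R$ be the set of points that lie in infinitely many humps.

**Lemma 4.** *Assume only that $\operatorname{dev}(f,I)\le A$ for all cells. If $\mu_f$ is singular, then almost every level set of $f$ is finite.*

For perturbations of the Weierstrass–Cellerier function, this implication is due to Buczolich. Our proof follows the scheme of [A1].

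*Proof.* **Step 1: $f(R)$ is null.** Choose a null Borel set $Y$ such that $Z=[0,1]\setminus f^{-1}(Y)$ is null. If $U\supset Z$ is open, the maximal humps contained in $U$ cover $Z\cap R$ and have disjoint interiors. By (2), their images have total length at most $C_0|U|$. So $f(R)\subset Y\cup f(Z\cap R)$ is null.

**Step 2: truncated humps.** A *node* is a hump or $[0,1]$. The *successors* of a node $H$ are the maximal humps strictly contained in $H$. Let $H^t$ be $H$ with its successors removed. We claim that $f$ takes each value at most $b$ times on $H^t$.

Let $P$ be a child of $H$. If $P$ is a hump, it misses $H^t$. Otherwise suppose $s(P)>K+1$; the other sign is symmetric. For large $n$, partition $P$ into the successors of level at most $n$ that lie in $P$, and the remaining cells of level $n$. Let $f_n$ be the piecewise linear interpolant of $f$ for this partition.

By (1), along a descending chain of cells starting at $P$, the slope stays above $K+1$ until the first hump, where it is still above $1$. Hence $f_n(x')-f_n(x)\ge x'-x$ for $x<x'$ in $P$. On $P\cap H^t$ we have $f_n\to f$. So $f$ is injective there, which proves the claim.

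**Step 3: Borel–Cantelli.** For each node $H$, (2) gives $\sum|f(H')|\le C_0|H|$, where the sum is over the successors $H'$ of $H$. Hence almost every $y$ has both of these properties:

* $y\notin f(R)$;
* each node has only finitely many successors $H'$ with $y\in f(H')$.

For such $y$, the nodes whose images contain $y$ form a finitely branching tree. An infinite branch would shrink to a point of $R\cap f^{-1}(y)$. So the tree is finite, by König's lemma.

Each $x\in f^{-1}(y)$ lies in a shortest node $H$, and then $x\in H^t$. By Step 2, $f^{-1}(y)$ is finite. ∎

From now on assume both bounds on $\operatorname{dev}$.

**Lemma 5.** *(a) The set $R$ has full measure.*

*(b) There is $D$ such that every hump $H$ contains a hump $H'$ of depth at most $D$ with $f(H')\subset f(H\setminus H')$.*

*Proof.* We first show that there is $d_0$ such that
$$\text{every cell $I$ contains cells $I^\pm$ of depth $d_0$ with }\ \pm\big(s(I^\pm)-s(I)\big)\ge c/2. \tag{3}$$
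The function $e=f-f_I$ vanishes at the endpoints of $I$. By (1), applied to $e$, it oscillates by at most $(Kd+2A)b^{-d}|I|$ on a cell of depth $d$. So for a large fixed $d_0$, some endpoint $p$ of a cell of depth $d_0$ has $|e(p)|\ge c|I|/2$.

The mean slopes of $e$ on the two sides of $p$ have opposite signs and modulus at least $c/2$. Each is an average of numbers $s(Q)-s(I)$ with $Q$ of depth $d_0$. This proves (3).

(a) Let $I_n(x)$ be the cell of level $n$ containing $x$, which is unique for almost every $x$. Then $s(I_n(x))$ is a martingale with bounded increments. Such a martingale almost surely either converges to a finite limit or is unbounded in both directions.

By (3), in each block of $d_0$ steps it moves by at least $c/2$ with conditional probability at least $b^{-d_0}$. So convergence has probability zero. The martingale therefore changes sign infinitely often, and (1) gives $x\in R$.

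(b) By iterating (3), we find cells $J^+,J^-\subset H$ of a fixed depth $d_1$ with $s(J^+)\ge1$ and $s(J^-)\le-1$. Replacing $f$ by $-f$ if necessary, assume that $J^+$ is to the left of $J^-$.

Let $u$ be the left endpoint of $J^+$ and $v$ the right endpoint of $J^-$. Let $p$ maximize $f$ on $[u,v]$. With $h=b^{-d_1}|H|$, we have $f(u),f(v)\le f(p)-h$. Choose $x\in(u,p)$ with $f(x)=f(p)-h/2$.

By (2), a cell $Q\subset H$ of a large fixed depth that contains $x$ satisfies
$$f(Q)\subset\big(f(p)-h,\ f(p)\big)\subset f([p,v]).$$
In particular $p\notin Q$, so $Q$ is disjoint from $[p,v]$.

The slope $s(Q)$ is bounded by a constant. If $Q$ is not a hump, a bounded number of applications of (3) changes the sign of the slope, and by (1) some intermediate cell is a hump. So $Q$ contains a hump $H'$ of bounded depth. ∎

**Lemma 6.** *The measure $\mu_f$ is singular and has no atoms.*

*Proof.* Start with any hump $H_0$, and apply Lemma 5(b) repeatedly to obtain $H_0\supset H_1\supset\dots\supset H_k$. Put $r=|H_k|$, and let $y\in f(H_k)$.

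For $1\le m\le k$ there is $x_m\in H_{k-m}\setminus H_{k-m+1}$ with $f(x_m)=y$. Choose a cell $Q_m\subset H_{k-m}$ containing $x_m$ with
$$\frac r{bm}<|Q_m|\le\frac rm .$$
This cell is no longer than $H_{k-m+1}$ and is not contained in it, so their interiors are disjoint. Hence $Q_1,\dots,Q_k$ have disjoint interiors.

The depth of $Q_m$ in $H_{k-m}$ is at most $Dm+\log_b(bm)\le(D+1)m$. So (2) gives $|f(Q_m)|\le C_1r$, where $C_1=C_0(D+2)$. Writing $B(y,\rho)=[y-\rho,y+\rho]$, we conclude that
$$\mu_f\big(B(y,C_1r)\big)\ge\frac rb\sum_{m=1}^k\frac1m\qquad\text{for all }y\in f(H_k). \tag{4}$$

For $M\in\mathbb N$, let
$$E_M=\{x:\mu_f(B(f(x),\rho))\le M\rho\text{ for all }\rho>0\}.$$
Choose $k$ with $\sum_{m\le k}1/m>bC_1M$. By (4), every hump $H_0$ contains an interval of length at least $b^{-Dk}|H_0|$ that misses $E_M$. So no point of $R$ is a density point of $E_M$, and $|E_M|=0$ by Lemma 5(a).

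Thus $\mu_f$ is carried by the set where its Hardy–Littlewood maximal function is infinite. That set is Lebesgue null, so $\mu_f$ is singular.

Finally, every hump has $|f(H)|\ge c|H|$. By (2), cells of a large fixed depth that contain a maximum point and a minimum point of $f|_H$ have disjoint images. One of them misses any given level set. The same density argument shows that every level set is null. ∎

**Proof of Theorem 3.** If $g\in C^1$, then $\operatorname{dev}(g,I)\to0$ uniformly as $|I|\to0$. So Lemma 6 applies to $f+g$.

If $g$ is Lipschitz, the Lusin–Whitney theorem gives $g_i\in C^1$ with $|\{g_i\neq g\}|\to0$. Then $\mu_{f+g_i}\to\mu_{f+g}$ in total variation, so $\mu_{f+g}$ is singular and has no atoms. Since $\operatorname{dev}(f+g,I)$ is bounded, Lemma 4 applies to $f+g$.

It remains to check the examples. In (ii), on a cell $I$ of level $n$, the function $f-f_I$ is the tail of the series from index $n$. Hence $1/2\le\operatorname{dev}(f,I)\le1$.

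In (i), let $I$ have centre $x_I$. The terms with $\Lambda^n|I|\le1$ have a sum whose second derivative is $O(1/|I|)$. The other terms have sum $O(|I|)$. Hence
$$|f(x)-f_I(x)|\le C\big(|I|+|x-x_I|^2/|I|\big)\qquad(x\in\mathbb R), \tag{5}$$
which gives the upper bound.

For the lower bound, write $\hat\chi(\xi)=\int\chi(u)e^{-2\pi i\xi u}du$. Choose a Schwartz function $\chi$ with $\hat\chi$ supported in $(1/\Lambda,\Lambda)$ and $\hat\chi(1)=1$. It annihilates affine functions and selects one term of the series, so
$$\Big|\int(f-f_I)(x_I+\Lambda^{-n}u)\chi(u)\,du\Big|=\tfrac12\Lambda^{-n}.$$
Given $T\ge1$, choose $n\ge0$ with $T\le\Lambda^n|I|<\Lambda T$. Using (5) outside $I$, we get
$$\tfrac12\le\Lambda T\|\chi\|_1\operatorname{dev}(f,I)+\frac CT\int u^2|\chi(u)|\,du .$$
Fixing $T$ large gives the lower bound. ∎

**Proof of Theorem 1(a).** The Takagi case is example (ii). Now let $\phi\in C^2$ and $\lambda=1/b$. For $I=[jb^{-n},(j+1)b^{-n}]$,
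$$b^nW\Big(\frac{x+j}{b^n}\Big)=W(x)+G(x),\qquad G(x)=\sum_{i=1}^nb^i\phi\Big(\frac{x+j}{b^i}\Big),$$
and $|G''|\le\|\phi''\|_\infty$. So $\operatorname{dev}(W,I)=\operatorname{dev}(W+G,[0,1])$ is bounded above.

If its infimum were zero, $W$ would be a uniform limit on $[0,1]$ of functions with uniformly bounded second derivatives. It would then be Lipschitz, contrary to assumption. So Theorem 3 applies. ∎

## 3. The supercritical case: copies and their slopes

In Sections 3–5 we assume that $\lambda b>1$, and that $\phi$ is continuous, $1$-periodic, and $C^2$ on each closed cell of level one. Put
$$\gamma=\frac1{\lambda b}=b^{-(1-\alpha)}\in(1/b,1).$$

Let $\Omega=\{0,\dots,b-1\}^{\mathbb N}$, with the uniform product measure $\mathbb P$. For a word $u$ of length $n$, set
$$\tau_ux=\frac{x+u_1+u_2b+\dots+u_nb^{n-1}}{b^n}.$$
The intervals $\tau_u[0,1]$ are the cells of level $n$, and $\tau_{uv}=\tau_v\circ\tau_u$. Write $\omega|j$ for the first $j$ letters of $\omega\in\Omega$, and define on $[0,1]$
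$$\Gamma_\omega(x)=\sum_{j\ge1}\lambda^{-j}\big(\phi(\tau_{\omega|j}x)-\phi(\tau_{\omega|j}0)\big),\qquad F_\omega=W+\Gamma_\omega .$$
The functions $\Gamma_\omega$ are uniformly bounded in $C^2[0,1]$. Iterating $W(x)=\phi(x)+\lambda W(bx)$ gives
$$\lambda^{-n}F_\omega(\tau_ux)=F_{u\omega}(x)+\text{const}\qquad(u\text{ of length }n). \tag{6}$$
Here and below, "const" is independent of $x$.

For $0<x<1$, let $m_x$ be the law under $\mathbb P$ of the slope
$$S(x,\omega)=\Gamma_\omega'(x)=\sum_{j\ge1}\gamma^j\phi'(\tau_{\omega|j}x).$$
All the $m_x$ are supported in one bounded interval. Consider the following hypothesis.

**(S)** There is $\beta_0>\alpha$ such that, for almost every $x$,
$$\liminf_{\rho\to0}\frac{\log m_x(B(t,\rho))}{\log\rho}\ge\beta_0\quad\text{for $m_x$-almost every }t.$$

**Theorem 7.** *If (S) holds, then the conclusions of Theorem 1(b) hold for $W+g$, for every Lipschitz $g$.*

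**Deduction of Theorem 1(b).** We verify (S) in each case. The slopes in [Sh, Re] differ from ours only by the constant factor $\gamma$.

*Cosine.* Shen [Sh, Theorem 1.2] proved that for $\phi=\cos2\pi x$, every integer $b\ge2$ and every $\gamma\in(1/b,1)$, the measure $m_x$ is absolutely continuous for almost every $x$. So (S) holds with $\beta_0=1$. This case suffices for Corollary 2.

*Analytic $\phi$.* Ren [Re, Theorems A, 2.1 and 3.1] proved the following alternative. Either $S(\cdot,\omega)$ is independent of $\omega$, or, for almost every $x$, the measure $m_x$ is exact dimensional of dimension $\min\{1,\log b/\log(1/\gamma)\}$. This dimension equals $1$ here, so the second case gives (S).

In the first case all the $F_\omega$ equal one function $F$. By (6), its increment over each cell of level $n$ is $\lambda^n(F(1)-F(0))$. Summing over the cells and using $\lambda b\ne1$ shows that all these increments vanish. So $F$ is constant and $W$ is Lipschitz, which is excluded.

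*Takagi functions.* Here $m_x$ is the law of $\sum_{j\ge1}\pm\gamma^j$ with independent fair signs. Let $k=\lceil1/(1-\alpha)\rceil$, so that $\gamma^k\le1/2$. The subsum over multiples of $k$ has a law $m'$ that is either uniform on an interval or the natural measure on a Cantor set of ratio $\gamma^k$. Thus $m'(B(t,\rho))\le C\rho^{\beta_0}$, with
$$\beta_0=\frac1{k(1-\alpha)}>\frac1{2-\alpha}>\alpha .$$
Since $m_x$ is the convolution of $m'$ with a probability measure, it satisfies the same bound. ∎

We now assume (S) and prove Theorem 7. The first step makes (S) quantitative.

**Lemma 8.** *There are $\beta>\alpha$, $\epsilon>0$ and $C$ such that, for all $x\in(0,1)$ and $0<\rho\le1$,*
$$m_x\{t:m_x(B(t,\rho))>\rho^\beta\}\le C\rho^\epsilon .$$

*Proof.* Let $S_n$ be the sum of the first $n$ terms of $S$. Let $\mathcal Q_n^x$ be the partition of $\Omega$ by the value of $\lfloor\gamma^{-n}S_n(x,\omega)\rfloor$. Its atoms are unions of cylinders of length $n$. We have $|S-S_n|\le C\gamma^n$ and $|\partial_xS_n|\le C$. For $u$ of length $n$,
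$$S_{n+k}(x,u\omega)=S_n(x,u)+\gamma^nS_k(\tau_ux,\omega).$$
Call two partitions *$M$-comparable* if each atom of either meets at most $M$ atoms of the other. The relations above give a constant $M$ with three properties.

1. Each atom of $\mathcal Q^x_{n+k}$ meets at most $M$ atoms of $\mathcal Q^x_n$.
2. On the cylinder $[u]$, identified with $\Omega$, the partitions $\mathcal Q^x_{n+k}$ and $\mathcal Q_k^{\tau_ux}$ are $M$-comparable.
3. If $|x-x'|\le b^{-k}$, then $\mathcal Q_k^x$ and $\mathcal Q_k^{x'}$ are $M$-comparable.

Let $H_n(x)$ be the entropy of $\mathcal Q_n^x$. Conditioning on a finer partition decreases entropy. So for $n\ge k$, properties 1–3 give
$$H_{n+k}(x)-H_n(x)\ge b^{-n}\sum_uH_k(\tau_ux)-2\log M\ge\int_0^1H_k-3\log M .$$
The atom of $\mathcal Q_k^x$ containing $\omega$ has probability at most $m_x(B(S(x,\omega),C\gamma^k))$. By (S) and Fatou's lemma, $\liminf_k k^{-1}\int_0^1H_k\ge\beta_0\log(1/\gamma)$. Iterating the last display with $k$ large, we obtain
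$$\liminf_{n\to\infty}\frac1n\inf_xH_n(x)\ge\beta_0\log(1/\gamma).$$

Fix $\alpha<\beta<\beta_1<\beta_0$. Then fix $k$ such that, for all $x$,
$$H_k(x)\ge k\beta_1\log(1/\gamma)+2\log M+1 .$$
For $\sigma>0$ put $Z_n(x)=\sum_{E\in\mathcal Q^x_n}\mathbb P(E)^{1+\sigma}$. As $\sigma\to0$, we have $\sigma^{-1}\log Z_k(x)\to-H_k(x)$. The convergence is uniform in $x$, because only finitely many partitions $\mathcal Q_k^x$ occur. So we can fix $\sigma>0$ with $\sup_xZ_k(x)\le(M^{-2}\gamma^{k\beta_1})^\sigma$.

Apply Hölder's inequality with property 1. Then apply Jensen's inequality over the cylinders in $E$, and property 2. This gives
$$Z_{n+k}(x)\le M^\sigma\sum_{E\in\mathcal Q_n^x}\mathbb P(E)^{1+\sigma}\sum_{E'\in\mathcal Q^x_{n+k}}\mathbb P(E'\mid E)^{1+\sigma}\le M^{2\sigma}Z_n(x)\sup_{x'}Z_k(x').$$
Hence $Z_n(x)\le C\gamma^{n\beta_1\sigma}$.

Let $\gamma^{n+1}<\rho\le\gamma^n$, and let $p_i$ be the probability of the atom of $\mathcal Q_n^x$ with label $i$. Then
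$$\int m_x(B(t,\rho))^\sigma\,dm_x(t)\le\sum_ip_i\Big(\sum_{|i'-i|\le C}p_{i'}\Big)^\sigma\le CZ_n(x)\le C\rho^{\beta_1\sigma}.$$
Markov's inequality gives the lemma with $\epsilon=(\beta_1-\beta)\sigma$. ∎

## 4. Cancellation between the copies

For a function $\chi$, write $\chi_r=r^{-1}\chi(\cdot/r)$. Fix a Schwartz function $\Phi$ with $\hat\Phi=1$ on $[-1,1]$ and $\hat\Phi$ supported in $[-2,2]$. Put $\psi=\Phi-\Phi_2$, so that $\hat\psi$ is supported in $\{1/2\le|\xi|\le2\}$.

For a bounded measurable $F$ on $[0,1]$, define
$$\Delta_rF(y)=(\mu_F*\psi_r)(y)=\int_0^1\psi_r(y-F(x))\,dx .$$
Adding a constant to $F$ only translates $\Delta_rF$. For $1\le p\le2$ and $\theta=1-1/p$, Minkowski's inequality gives
$$\|\Delta_rF\|_p\le Cr^{-\theta},\qquad\|\Delta_rF-\Delta_rG\|_p\le Cr^{-1-\theta}\|F-G\|_\infty. \tag{7}$$

**Lemma 9.** *Let $N\in\mathbb N$, $1/N\le\rho\le1$, $r>0$ and $v=r/(N\rho)$. Let $m$ be a measure of mass at most one on $[-T,T]$ that gives mass at most $w$ to every interval of length $\rho$. Let $h_0,\dots,h_{N-1}$ be Schwartz functions with Fourier support in $\{1/2\le r|\xi|\le2\}$. Then, for $1\le p\le2$,*
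$$\bigg(\int\Big\|\sum_jh_j(\cdot-vtj)\Big\|_p^p\,dm(t)\bigg)^{1/p}\le C_T\,(Nw)^\theta\Big(\sum_j\|h_j\|_p^p\Big)^{1/p}.$$

*Proof.* Fix a Schwartz function $\chi$ with $\hat\chi=1$ on $\{1/2\le|\xi|\le2\}$ and $\hat\chi$ supported in $\{1/4\le|\xi|\le4\}$. On arbitrary tuples $(h_j)$, consider the linear operator
$$\mathcal T(h_j)(t,y)=\sum_j(h_j*\chi_r)(y-vtj).$$
Its norm from $\ell^1(L^1)$ to $L^1(m\times dy)$ is at most $\|\chi\|_1$.

For the $L^2$ bound we use Gallagher's proof of the large sieve [G]. Let $Q(s)=\sum_{j<N}c_je^{-2\pi ijs}$, and divide $\mathbb R/\mathbb Z$ into $N$ equal arcs $J$. On each arc,
$$\max_J|Q|^2\le N\int_J|Q|^2+2\int_J|QQ'| .$$
Since $\|Q'\|_2\le2\pi N\|Q\|_2$, summation gives $\sum_J\max_J|Q|^2\le CN\sum|c_j|^2$.

Suppose $1/4\le r|\xi|\le4$. Then $1/(4N\rho)\le|\xi|v\le4$. So the set of $t\in[-T,T]$ with $\xi vt\in J\pmod 1$ is covered by $O_T(1)$ intervals of length $\rho$. Therefore
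$$\int|Q(\xi vt)|^2\,dm(t)\le C_TNw\sum|c_j|^2 .$$
Take $c_j=\hat h_j(\xi)\hat\chi(r\xi)$ and integrate in $\xi$. By Plancherel's theorem, $\mathcal T$ has norm at most $C_T(Nw)^{1/2}$ from $\ell^2(L^2)$ to $L^2(m\times dy)$.

The Riesz–Thorin theorem, with parameter $2\theta$, gives the norm $C_T(Nw)^\theta$ at exponent $p$. For the given functions, $h_j*\chi_r=h_j$. ∎

The next estimate is the main step.

**Proposition 10.** *There is $\kappa>0$ such that $\mathbb E\|\Delta_rF_\omega\|_1\le Cr^\kappa$ for $0<r\le1$.*

*Proof.* Take $\beta$ and $\epsilon$ from Lemma 8. Choose $\eta\in(0,1)$ with
$$\delta:=\beta(1-\eta)-\alpha>0 .$$
Then choose $p\in(1,2]$ so close to $1$ that
$$(2+\delta)\theta\le\min\{\eta,\ (1-\eta)\epsilon/2\}. \tag{8}$$
For $r>0$ put $a(r)=(\mathbb E\|\Delta_rF_\omega\|_p^p)^{1/p}$.

Let $r$ be small. Let $N=b^n$ be the least power of $b$ with $N^{\alpha-2+\eta}\le r$, and set
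$$v=N^{\alpha-2},\qquad\rho=\frac r{Nv}.$$
Then
$$r\ge N^{-2},\qquad v/r\le N^{-\eta},\qquad N^{\eta-1}\le\rho\le b^2N^{\eta-1}\le1 .$$

**Step 1: resampling.** Choose independently a uniform point $z\in(0,1)$ and sequences $\omega,\omega'$ with law $\mathbb P$. Let $u$ be the almost surely unique word of length $n$ with $z\in\tau_u[0,1]$. Both $u\omega$ and $u\omega'$ have law $\mathbb P$.

Put $t=S(z,\omega)$ and $t'=S(z,\omega')$. Given $(z,\omega')$, the variable $t$ has law $m_z$. By (6) and Taylor's formula at $z$, uniformly for $x\in[0,1]$,
$$\begin{aligned}F_{u\omega}(x)-F_{u\omega'}(x)&=N^\alpha(\Gamma_\omega-\Gamma_{\omega'})(\tau_ux)+\text{const}\\&=N^{\alpha-1}(t-t')x+\text{const}+O(v)\\&=v(t-t')\lfloor Nx\rfloor+\text{const}+O(v).\end{aligned}$$
So, up to a small error, changing $\omega$ translates the $N$ pieces of the graph vertically by an arithmetic progression.

For $0\le j<N$, define
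$$h_j(y)=\int_{j/N}^{(j+1)/N}\psi_r\big(y-F_{u\omega'}(x)+vt'j\big)\,dx .$$
These functions depend only on $(z,\omega')$. By (7),
$$\|\Delta_rF_{u\omega}\|_p\le\Big\|\sum_jh_j(\cdot-vtj)\Big\|_p+CN^{-\eta}r^{-\theta}. \tag{9}$$

**Step 2: the size of the pieces.** Let $e_j$ be the word of length $n$ with $\tau_{e_j}x=(x+j)/N$. By (6) and a change of variables,
$$\|h_j\|_p=N^{-1+\alpha\theta}\,\|\Delta_{N^\alpha r}F_{e_ju\omega'}\|_p .$$
If $j$ is chosen uniformly and independently, then $e_ju\omega'$ has law $\mathbb P$. Hence
$$\Big(\mathbb E\sum_j\|h_j\|_p^p\Big)^{1/p}=N^{-(1-\alpha)\theta}a(N^\alpha r). \tag{10}$$

**Step 3: the recursion.** Let $G_z=\{t:m_z(B(t,\rho))\le\rho^\beta\}$. The restriction of $m_z$ to $G_z$ gives mass at most $\rho^\beta$ to every interval of length $\rho$.

On the event $t\in G_z$, use (9), then Lemma 9 conditionally on $(z,\omega')$, and then (10). The complementary event has probability at most $C\rho^\epsilon$ by Lemma 8, and there we use the first bound in (7). The result is
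$$a(r)\le C(N\rho^\beta)^\theta N^{-(1-\alpha)\theta}a(N^\alpha r)+Cr^{-\theta}\big(N^{-\eta}+\rho^{\epsilon/p}\big).$$
We have $N^\alpha\rho^\beta\le CN^{-\delta}$ and $r^{-\theta}\le N^{2\theta}$. With (8), this gives
$$a(r)\le CN^{-\delta\theta}\big(a(N^\alpha r)+1\big). \tag{11}$$

**Step 4: solving the recursion.** Choose $r_0>0$ so that, for $r<r_0$, (11) holds with $CN^{-\delta\theta}\le1/2$ and $N^\alpha\ge2$. Put $A_k=\sup\{a(r):r\ge2^{-k}r_0\}$. Then $A_0<\infty$ by (7), and
$$A_{k+1}\le\max\{A_k,\ (A_k+1)/2\}.$$
So $a$ is bounded. Substituting this in (11) and using $N\ge r^{-1/2}$ gives $a(r)\le Cr^{\delta\theta/2}$.

The $F_\omega$ are uniformly bounded and $\psi$ decays rapidly. Hölder's inequality on a fixed interval therefore gives $\|\Delta_rF_\omega\|_1\le C\|\Delta_rF_\omega\|_p+Cr$ for $r\le1$. The proposition follows. ∎

We now pass from the random functions $F_\omega$ to every individual Lipschitz perturbation of $W$.

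**Proposition 11.** *There is $q>1$ with the following property. If $F=W+g$ and $\operatorname{Lip}(g)\le L$, then $\mu_F$ has a density whose $L^q$ norm is at most a constant $C_L$.*

*Proof.* For every $\omega$, the function $F-F_\omega=g-\Gamma_\omega$ has Lipschitz constant at most $L+C$. So for $u$ of length $n$, (6) gives
$$\lambda^{-n}F\circ\tau_u=F_{u\omega}+\text{const}+O_L(\gamma^n).$$
Split $[0,1]$ into cells of level $n$, and use the scale invariance of the $L^1$ norm together with (7):
$$\|\Delta_{\lambda^nr}F\|_1\le b^{-n}\sum_u\|\Delta_r(\lambda^{-n}F\circ\tau_u)\|_1\le b^{-n}\sum_u\|\Delta_rF_{u\omega}\|_1+C_L\frac{\gamma^n}r .$$
The left side does not depend on $\omega$. Averaging over $\omega$ and applying Proposition 10 gives
$$\|\Delta_{\lambda^nr}F\|_1\le Cr^\kappa+C_L\gamma^n/r\qquad(0<r\le1).$$

Given $0<\varrho\le1$, choose $n\ge0$ with $(\lambda\sqrt\gamma)^{n+1}<\varrho\le(\lambda\sqrt\gamma)^n$. Put $r=\lambda^{-n}\varrho$, which is comparable to $\gamma^{n/2}$. We obtain
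$$\|\Delta_\varrho F\|_1\le C_L\varrho^{\kappa'},$$
with $\kappa'>0$ independent of $g$.

Also $\|\Delta_\varrho F\|_\infty\le C/\varrho$. So with $q=1+\kappa'/2$, we have $\|\Delta_\varrho F\|_q^q\le C_L\varrho^{\kappa'/2}$. Therefore
$$\mu_F*\Phi_{2^{-k}}=\mu_F*\Phi+\sum_{i=1}^k\Delta_{2^{-i}}F$$
converges in $L^q$ as $k\to\infty$, to a function of norm at most $C_L$. It also converges to $\mu_F$ as a distribution. ∎

## 5. Level sets: proof of Theorem 7

Fix $F=W+g$. Constants may now depend on $\operatorname{Lip}(g)$.

For every word $u$ of length $n$, (6) shows that $\lambda^{-n}F\circ\tau_u=W+g_u$, where $\operatorname{Lip}(g_u)$ is bounded independently of $u$ and $n$. So Proposition 11 applies uniformly to all these copies.

For a cell $I$, let $\ell_I$ be the density of the image under $F$ of Lebesgue measure on $I$, and put $\ell=\ell_{[0,1]}$. Rescaling gives, for $I$ of level $n$,
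$$|F(I)|\le C\lambda^n,\qquad\int\ell_I=b^{-n},\qquad\int\ell_I^q\le Cb^{-nq}\lambda^{-n(q-1)}. \tag{12}$$

**Positivity.** By (12) and Hölder's inequality, $|\{\ell_I>0\}|\ge c'\lambda^n$ for some $c'>0$. Up to a null set, $\{\ell_I>0\}\subset F(I)\cap\{\ell>0\}$.

Every $y\in F([0,1])$ belongs to $F(I)$ for some cell $I$ of each level. Hence
$$\big|\{\ell>0\}\cap B(y,C\lambda^n)\big|\ge c'\lambda^n\qquad\text{for all }n.$$
So no point of $F([0,1])$ is a density point of $\{\ell=0\}$. Thus $\ell>0$ almost everywhere on $F([0,1])$.

**Upper bound.** Let $N_n(y)$ be the number of cells $I$ of level $n$ with $y\in F(I)$. By (12), $\int N_n\le Cb^{n(1-\alpha)}$. So $\sum_nn^{-2}b^{-n(1-\alpha)}N_n(y)$ is finite for almost every $y$. For these $y$, the upper box dimension of $F^{-1}(y)$ is at most $1-\alpha$.

**Lower bound.** Disintegrate Lebesgue measure over $F$. By positivity, for almost every $y\in F([0,1])$ we obtain a probability measure $\nu_y$ on $F^{-1}(y)$ with $\nu_y(I)=\ell_I(y)/\ell(y)$ for all cells $I$. By (12),
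$$\int\sum_{I\text{ of level }n}\ell_I(y)^q\,dy\le Cb^{-n(1-\alpha)(q-1)}.$$
Summing over $n$ with weights $n^{-2}$ as before, we find that for almost every such $y$,
$$\sum_{I\text{ of level }n}\nu_y(I)^q\le C_y\,n^2\,b^{-n(1-\alpha)(q-1)}\qquad(n\ge1).$$

Fix such a $y$ and $0<d<1-\alpha$. Call a cell $I$ *heavy* if $\nu_y(I)>|I|^d$. The heavy cells of level $n$ have total $\nu_y$-mass at most
$$C_y\,n^2\,b^{-n(1-\alpha-d)(q-1)},$$
which is summable in $n$. So for some $n_0$, the set $E$ of points lying in no heavy cell of level at least $n_0$ has $\nu_y(E)>0$.

The restriction of $\nu_y$ to $E$ gives mass at most $|I|^d$ to every cell of level at least $n_0$. By the mass distribution principle, $\dim_HF^{-1}(y)\ge d$. Letting $d\uparrow1-\alpha$ completes the proof of Theorem 7, and hence of Theorem 1 and Corollary 2. ∎

## References

[A1] P. C. Allaart, *How large are the level sets of the Takagi function?*, Monatsh. Math. 167 (2012), 311–331.

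[A2] P. C. Allaart, *On the level sets of the Takagi–van der Waerden functions*, J. Math. Anal. Appl. 419 (2014), 1168–1180.

[AHP] J. M. Anderson, E. A. Housworth and L. D. Pitt, *The spectral theory of multiplication operators and recurrence properties for nondifferentiable functions in the Zygmund class $\Lambda_a^*$*, Mathematika 39 (1992).

[AP] J. M. Anderson and L. D. Pitt, *Probabilistic behaviour of functions in the Zygmund spaces $\Lambda^*$ and $\lambda^*$*, Proc. London Math. Soc. 59 (1989).

[ARW] A. Algom, F. Rodriguez Hertz and Z. Wang, *Absolutely continuous convolutions and projections of fractal measures*, arXiv:2609.36035.

[B1] Z. Buczolich, *Irregular 1-sets on the graphs of continuous functions*, Acta Math. Hungar. 121 (2008).

[B2] Z. Buczolich, *Occupation measure and level sets of the Weierstrass–Cellerier function*, in Recent Developments in Fractals and Related Fields, Birkhäuser, 2010.

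[BKM] Z. Buczolich, A. Käenmäki and B. Maga, *Level sets of prevalent Weierstrass functions*, arXiv:2507.15591.

[F] K. J. Falconer, *Hausdorff dimension and the exceptional set of projections*, Mathematika 29 (1982).

[G] P. X. Gallagher, *The large sieve*, Mathematika 14 (1967).

[GH] D. Geman and J. Horowitz, *Occupation densities*, Ann. Probab. 8 (1980), 1–67.

[IMP] P. Imkeller, O. Menoukeu Pamen and F. Proske, *Takagi type functions and dynamical systems: the smoothness of the SBR measure and the existence and smoothness of local time*, arXiv:2107.07185.

[JS] X. Jin and T. Sahlsten, *Absolute continuity of projections and dimension conservation for self-similar sets and measures*, arXiv:2609.29301.

[Le] F. Ledrappier, *On the dimension of some graphs*, Contemp. Math. 135 (1992).

[Li] P. Liu, *Hausdorff dimension of graphs of Weierstrass-type functions*, arXiv:2612.15169.

[LSS] G. Leclerc, M. Sabri and T. Sahlsten, *Arbitrarily fast quantum dispersion in long-range crystals*, arXiv:2608.27326.

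[Re] H. Ren, *A dichotomy for the dimension of SRB measure*, arXiv:2208.04576.

[Ro] J. Romanowska, *Measure and Hausdorff dimension of randomized Weierstrass-type functions*, Nonlinearity 27 (2014).

[Sh] W. Shen, *Hausdorff dimension of the graphs of the classical Weierstrass functions*, Math. Z. 289 (2018); arXiv:1505.03986.

[SS] P. Shmerkin and B. Solomyak, *Absolute continuity of self-similar measures, their projections and convolutions*, Trans. Amer. Math. Soc. 368 (2016).
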